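\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\oP}{\overline P}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
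\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{K-moduli walls for plane curves of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all walls for the K-moduli spaces $\oP_{d,c}$ of plane curves in every degree $d\geq4$, in terms of Markov triples and lattice segments. They were previously known for $d\leq 6$. We show that the number of walls is $d^{10/3+o(1)}$, find the asymptotic position of the last wall, and decide which degenerations of $\bP^2$ occur. We also prove that $\oP_{d,c'}\dashrightarrow\oP_{d,c}$ is a birational contraction whenever $c<c'$. This answers a question of Ascher, DeVleming and Liu.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Fix an integer $d\geq4$ and a rational number $0<c<\frac3d$. For a smooth plane curve $C$ of degree $d$, the log Fano pair $(\bP^2,cC)$ is K-stable. Ascher, DeVleming and Liu \cite{ADL} constructed the K-moduli space $\oP_{d,c}$ which compactifies the moduli of these pairs. It is the GIT quotient when $c$ is small, and it changes at finitely many values of $c$, called walls. They found the first wall in every degree and all walls for $d=4,5,6$.

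In higher degree the list of walls has remained unknown. The number of degenerations of $\bP^2$ involved is unbounded as $d$ grows, and no classification of the singular curves is available, so a case by case analysis is not possible.

A second open problem concerns the direction of the wall crossings. A birational map is a \emph{birational contraction} if its inverse contracts no divisor.

\begin{question}[{\cite[Question 9.3]{ADL}}]\label{q:ADL}
Is $\oP_{d,c'}\dashrightarrow\oP_{d,c}$ a birational contraction for all $0<c<c'<\frac3d$?
\end{question}

A positive answer means that all the spaces $\oP_{d,c}$ arise from the last one as in the Hassett--Keel program \cite[Theorem 9.4]{ADL}. It is known when $3\mid d$ or $d<13$ \cite[Theorem 9.5]{ADL}; see also the recent discussion in \cite{AL}. This paper solves both problems in every degree.

\subsection{Main results}
A \emph{Markov triple} is a triple $\ba=(a_1,a_2,a_3)$ of positive integers with $a_1\leq a_2\leq a_3$ and $a_1^2+a_2^2+a_3^2=3a_1a_2a_3$. We put
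\[
N=a_1a_2a_3,\qquad a_0=3a_1a_2-a_3 ,
\]
and attach to $\ba$ the two surfaces
\[
\bP_\ba=\bP(a_1^2,a_2^2,a_3^2),\qquad
X_\ba=\{x_1x_2=y^{a_3}+z^{a_0}\}\subset\bP(a_1^2,a_2^2,a_0,a_3).
\]
We also attach to it a triangle and a parametrized line in the plane of that triangle:
\[
\Delta_d(\ba)=\Big\{m\in\bR_{\geq0}^3\ \Big|\ \sum a_i^2m_i=dN\Big\},\qquad
p(s)=\Big(\frac d3+s\Big(1-\frac N{a_i^2}\Big)\Big)_{i=1,2,3}.
\]
Throughout the paper the coefficient $c\in(0,\frac3d)$ and the parameter $s>0$ are related by
\begin{equation}\label{eq:s}
s=\frac1c-\frac d3 .
\end{equation}

\begin{thm}\label{thm:walls}
Let $d\geq4$. A number $c\in(0,\frac3d)$ is a wall if and only if one of the following holds for some Markov triple $\ba\neq(1,1,1)$.
\begin{enumerate}
\item[(I)] There are integer points $m,m'\in\Delta_d(\ba)$, possibly equal, such that the segment $[m,m']$ meets the line $p(\bR)$ exactly in the point $p(s)$.
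\item[(II)] We have $a_0\geq2$, and there are integers $e\geq1$ and $i,j,k\geq0$ with
\begin{gather*}
s=\frac{a_1a_2e}{a_2^2-a_1^2},\qquad a_0i+a_3j+a_0a_3k=a_2(a_1d-a_2e),\\
i\leq\frac d3+s\Big(1-\frac{a_1a_2}{a_0}\Big),\qquad
j\leq\frac d3+s\Big(1-\frac{a_1a_2}{a_3}\Big).
\end{gather*}
\end{enumerate}
Case \textup{(I)} requires $a_3\leq d$, and case \textup{(II)} requires $a_2\leq d$.
\end{thm}

The pairs responsible for the wall lie on $\bP_\ba$ in case (I) and on $X_\ba$ in case (II), and we say that the wall \emph{comes from} that surface. Their equations are given in Propositions \ref{pro:toric} and \ref{pro:nontoric}. Table \ref{tab:walls} lists the walls for $d\leq9$. Its first three rows agree with \cite{ADL}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|l|}
\hline
$d$ & walls\\ \hline
$4$ & $\frac38$\\ \hline
$5$ & $\frac37,\ \frac8{15},\ \frac6{11},\ \frac{63}{115},\ \frac{54}{95}$\\ \hline
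$6$ & $\frac14$\\ \hline
$7$ & $\frac3{11},\ \frac6{19},\ \frac13,\ \frac{12}{35},\ \frac{15}{43},\ \frac{21}{59},\ \frac38,\ \frac{15}{37}$\\ \hline
$8$ & $\frac3{16},\ \frac3{10},\ \frac{15}{44},\ \frac8{23},\ \frac{207}{592},\ \frac6{17},\ \frac{63}{178},\ \frac{171}{476},\ \frac{21}{58},\ \frac{54}{149},\ \frac{153}{418}$\\ \hline
$9$ & $\frac15,\ \frac29,\ \frac3{13},\ \frac4{17},\ \frac5{21},\ \frac7{29},\ \frac9{37},\ \frac14,\ \frac7{27},\ \frac5{19},\ \frac3{11},\ \frac27,\ \frac5{17}$\\ \hline
\end{tabular}
\medskip
\caption{K-moduli walls for plane curves of degree at most $9$}
\label{tab:walls}
\end{table}

The list is explicit enough to be analysed as $d\to\infty$.

\begin{thm}\label{thm:asymptotics}
Put $\gamma=\gcd(d,3)$.
\begin{enumerate}
\item The number of walls in degree $d$ is $d^{10/3+o(1)}$.
\item The last wall $c_{\max}$ satisfies $1-\frac d3c_{\max}\geq\gamma/d^2$ for all $d\geq4$, and
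\[
1-\frac d3c_{\max}=\frac{\gamma+o(1)}{d^2}.
\]
\end{enumerate}
\end{thm}

Our next result identifies the surfaces in the K-moduli stacks. A \emph{Manetti surface} is a projective klt surface with a $\bQ$-Gorenstein smoothing to $\bP^2$. Call a positive integer $n$ \emph{$d$-admissible} if $d=3q+rn$ for some integers $q\geq0$ and $r\geq1$.

\begin{thm}\label{thm:surfaces}
A Manetti surface $X$ occurs in the K-moduli stack of degree $d$ for some coefficient if and only if the Cartier index of $K_X$ at each singular point is $d$-admissible. In that case $(X,\frac3dD)$ is klt for a general effective divisor $D$ with $3D+dK_X\sim0$.
\end{thm}

This leads to the answer to Question \ref{q:ADL}.

\begin{thm}\label{thm:MMP}
Let $d\geq4$.
\begin{enumerate}
\item For $0<c<c'<\frac3d$ the map $\oP_{d,c'}\dashrightarrow\oP_{d,c}$ is a birational contraction.
\item If $\Lambda_c$ denotes the CM $\bQ$-line bundle with coefficient $c$, then
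\[
\oP_{d,c}\cong\Proj R\big(\oP_{d,\frac3d-\epsilon},\Lambda_c\big)\qquad(0<\epsilon\ll1).
\]
\item The divisors created by the wall crossings correspond bijectively to the Markov triples $\ba\neq(1,1,1)$ with $a_3$ $d$-admissible. The divisor $E_\ba$ appears at the smallest wall $c_\ba$ that comes from a surface with a singularity of type $\frac1{a_3^2}(a_1^2,a_2^2)$. If $c$ is not a wall, the discriminant and the $E_\ba$ with $c_\ba<c$ form a basis of $\Cl(\oP_{d,c})_\bQ$.
\end{enumerate}
\end{thm}

\subsection*{Relations to other works}
\subsubsection*{(1)}
The criterion for K-stability in complexity one goes back to Ilten and S\"u\ss\ \cite{IS}. It was used to find walls for plane quintics in \cite{ADL}. Pan, Si and Wu \cite{PSW} found the walls for del Pezzo pairs of degree $8$ by listing the $\bG_m$-invariant curves on the possible surfaces, and Section \ref{sec:walls} uses the same reduction. The walls for curves of bidegree $(3,3)$ on $\bP^1\times\bP^1$ are determined in \cite{ADLLZ}. Each of these computations concerns one degree and a few surfaces. To handle all degrees together we use the classification of Manetti surfaces with a torus action by Hausen, Kir\'aly and Wrobel \cite{HKW}.

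\subsubsection*{(2)}
The index bounds in \cite{Hac04} and \cite[Section 4]{ADL} come from a congruence for the monomials in the local equation of the curve. In \cite{ADL} it is combined with the local-to-global volume inequality. We use the same two ingredients, with a weighted blowup adapted to the singularity. This turns the bound into the exact condition of Theorem \ref{thm:surfaces}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} states the results on K-stability that we use. Section \ref{sec:degenerations} treats Manetti surfaces and proves Theorem \ref{thm:surfaces}. Section \ref{sec:walls} proves Theorem \ref{thm:walls}. Section \ref{sec:explicit} derives Table \ref{tab:walls} and Theorem \ref{thm:asymptotics}. Section \ref{sec:MMP} proves Theorem \ref{thm:MMP}, and Section \ref{sec:further} gives two consequences and a question.

\section{Preliminaries on K-stability and K-moduli}\label{sec:prelim}

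\subsection{The valuative criterion}
We work over $\bC$. Let $(X,B)$ be a pair with $-K_X-B$ ample, and let $v$ be a quasi-monomial valuation. Write $A_{X,B}(v)$ for the log discrepancy, $S_{X,B}(v)$ for the expected vanishing order of $-K_X-B$, and $\beta=A-S$. By \cite{Fuj,Li17,BX}, the pair is K-semistable (resp.\ K-stable) if and only if $\beta(v)\geq0$ (resp.\ $\beta(v)>0$) for all divisorial $v$. A K-semistable pair is klt and has $\beta(v)\geq 0$ for all quasi-monomial $v$.

\begin{thm}[\cite{Liu,LL}]\label{thm:volume}
Let $(X,B)$ be a K-semistable log Fano surface, and let $v$ be centered at a closed point. Then
\[
(K_X+B)^2\leq\tfrac94\,A_{X,B}(v)^2\vol(v).
\]
\end{thm}

\subsection{Torus actions}
Let a torus $T$ act on $(X,B)$. For a real cocharacter $\xi$ and a $T$-invariant valuation $v$, the \emph{twist} $v_\xi$ is the invariant valuation with $v_\xi(f)=v(f)+\langle\chi,\xi\rangle$ on rational functions $f$ of weight $\chi$. The twist of the trivial valuation is denoted $\wt_\xi$, and $\Fut(\xi):=\beta(\wt_\xi)$.

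\begin{thm}\label{thm:torus}
In this situation the following hold.
\begin{enumerate}
\item \textup{(\cite{Li22,XZ})} The function $\Fut$ is linear, and $\beta(v_\xi)=\beta(v)+\Fut(\xi)$.
\item \textup{(\cite{Zhu})} The pair is K-semistable if and only if $\beta(v)\geq0$ for all $T$-invariant divisorial $v$.
\item \textup{(\cite{XZ,LXZ})} Suppose that the pair is K-polystable and that $T$ is a maximal torus of $\Aut(X,B)$. Then there is $\eta>0$ such that every $T$-invariant divisorial $v$ not of the form $\wt_\xi$ has a twist with $A(v_\xi)\geq(1+\eta)S(v_\xi)$.
\end{enumerate}
\end{thm}

\subsection{K-moduli of plane curves}
A \emph{Manetti pair} of degree $d$ consists of a Manetti surface $X$ and an effective Weil divisor $D$ with $3D+dK_X\sim0$. We write $H=-\frac13K_X$, so that $H^2=1$. We write $A_c,S_c,\beta_c,\Fut_c$ for the invariants of $(X,cD)$; they are affine functions of $c$. By \eqref{eq:s},
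\begin{equation}\label{eq:scale}
1=c\Big(\frac d3+s\Big),\qquad -K_X-cD\sim_\bQ3cs\,H .
\end{equation}
Let $\cP_d$ be the stack of $\bQ$-Gorenstein families of Manetti pairs of degree $d$. The K-moduli stack $\cP_{d,c}$ is the open substack where $(X,cD)$ is K-semistable (see \cite[Section 4]{ADL} and Lemma \ref{lem:deform} below).

\begin{thm}[\cite{ADL}; ampleness by \cite{XZ,LXZ}]\label{thm:Kmoduli}
The stack $\cP_{d,c}$ has a normal projective good moduli space $\oP_{d,c}$, whose points are the K-polystable pairs. Over the open locus of K-stable pairs it is a coarse moduli space. Moreover:
\begin{enumerate}
\item $\cP_{d,c}$ is locally constant in $c$ outside a finite set of rational numbers. The smallest such set is the set of \emph{walls}. At a wall there are open immersions $\cP_{d,c\pm\epsilon}\subset\cP_{d,c}$, which induce projective birational morphisms $\oP_{d,c\pm\epsilon}\to\oP_{d,c}$.
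\item For small $c$ the only surface in $\cP_{d,c}$ is $\bP^2$.
\item The CM $\bQ$-line bundle descends to an ample class on $\oP_{d,c}$. After division by $(3-cd)^2$ it is an affine function of the coefficient.
\end{enumerate}
\end{thm}

We will also use the following case of interpolation \cite[Proposition 2.13]{ADL}.

\begin{lem}\label{lem:interpolation}
Let $(X,D)$ be a Manetti pair with $(X,\frac3dD)$ klt. Then $(X,cD)$ is K-stable for $c$ close to $\frac3d$. If it is K-semistable for some $c\geq0$, then it is K-stable for all coefficients in $(c,\frac3d)$.
\end{lem}

\begin{proof}
There are constants $\epsilon,C>0$ with $A_{3/d}\geq\epsilon A_0$ and $S_0\leq CA_0$. Hence $\beta_c\geq(\epsilon-C(1-\frac{cd}3))A_0$, which gives the first claim. For the second, $\beta_c(v)$ is affine in $c$ and has the positive value $A_{3/d}(v)$ at $c=\frac3d$.
\end{proof}

\section{Manetti surfaces and K-semistable degenerations}\label{sec:degenerations}

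\subsection{Geometry of Manetti surfaces}
The entries of a Markov triple are pairwise coprime, and none is divisible by $3$ or $4$. The numbers $a_0,a_1,a_2$ again solve the Markov equation, and $a_0a_3=a_1^2+a_2^2$. If $\ba\neq(1,1,1)$, then $a_0\leq a_2$, and therefore
\begin{equation}\label{eq:markov}
2a_1a_2\leq a_3<3a_1a_2 .
\end{equation}

\begin{thm}\label{thm:manetti}
Manetti surfaces have the following properties.
\begin{enumerate}
\item \textup{(\cite[Corollary 1.2, Proposition 3.1]{HP})} They are exactly the surfaces obtained from some $\bP_\ba$ by a $\bQ$-Gorenstein smoothing of a subset of its singular points. They have Picard number one. The $i$-th vertex of $\bP_\ba$ has type $\frac1{n^2}(1,n\alpha-1)$ with $\gcd(n,\alpha)=1$ and index $n=a_i$. For $n>1$ its $\bQ$-Gorenstein deformation space is a smooth curve germ with smooth general fiber. The map from the $\bQ$-Gorenstein deformation space of a Manetti surface to the product of those of its singular points is smooth.
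\item \textup{(\cite[Proposition 6.2]{Hac13})} A Manetti surface is determined up to isomorphism by its singularities.
\item \textup{(\cite[Theorem 1.3 and Section 4]{HKW})} A Manetti surface with a nontrivial $\bG_m$-action is either some $\bP_\ba$, or some $X_\ba$ with $a_0\geq2$. In the second case it is not toric, its class group is $\bZ$, and its Cox ring is its weighted homogeneous coordinate ring.
\end{enumerate}
\end{thm}

The singularities of $X_\ba$ have types $\frac1{a_1^2}(a_0,a_3)$ and $\frac1{a_2^2}(a_0,a_3)$. Since $a_0a_3=a_1^2+a_2^2$, these are also the types of the first two vertices of both $\bP_\ba$ and $\bP(a_1^2,a_2^2,a_0^2)$. For $\ba\neq(1,1,1)$ let $Y_\ba$ be the surface obtained from $\bP_\ba$ by smoothing the first two vertices.

\begin{lem}\label{lem:largest}
A singular Manetti surface is a partial smoothing of some $\bP_\ba$ in which the third vertex is not smoothed. The $Y_\ba$ are pairwise non-isomorphic, and they are all the Manetti surfaces with exactly one singular point.
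\end{lem}

\begin{proof}
If the third vertex is smoothed, Theorem \ref{thm:manetti}(2) allows us to replace $a_3$ by the smaller number $a_0$ and reorder. This process terminates, which proves the first and last claims.

Suppose that $Y_\ba\cong Y_{\ba'}$, so $a_3=a_3'=n$. After possibly exchanging $a_1'$ and $a_2'$, we have $(a_1a_2')^2\equiv(a_1'a_2)^2\pmod{n^2}$. Multiply the Markov equation of $\ba$ by $a_2'^2$ and that of $\ba'$ by $a_2^2$, and subtract. This shows that $n$ divides $h=a_1a_2'-a_1'a_2$. The odd part $n_0$ of $n$ is then prime to $a_1a_2'+a_1'a_2$, so $n_0^2\mid h$. But $|h|<n^2/4\leq n_0^2$ by \eqref{eq:markov}. Hence $h=0$ and $\ba=\ba'$.
\end{proof}

The next lemma is essentially \cite[Theorem 3.12]{Hac04}.

\begin{lem}\label{lem:deform}
The map from $\cP_d$ to the stack of Manetti surfaces is smooth, and its fibers are projective spaces.
\end{lem}

\begin{proof}
Let $(X,D)$ be a Manetti pair. The local class groups of $X$ have order prime to $3$, and $\operatorname{Pic}X$ is torsion free. So the class of $D$ is determined by $d$, and $D-kK_X$ is Cartier for a suitable integer $k$. In a $\bQ$-Gorenstein deformation the sheaf $\omega^{[k]}$ is flat and commutes with base change. Line bundles extend uniquely because $H^1(\cO_X)=H^2(\cO_X)=0$. Thus $\cO_X(D)$ extends flatly. Its higher cohomology vanishes by Kawamata--Viehweg vanishing, so all its sections extend.
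\end{proof}

It follows that $\cP_d$ is smooth and irreducible, and that the pairs with singular surface form a divisor. The irreducible components of this divisor are
\[
\cE_\ba=\Big\{(X,D)\ \Big|\ X\text{ has a singular point of type }\tfrac1{a_3^2}(a_1^2,a_2^2)\Big\},\qquad\ba\neq(1,1,1).
\]
A general point of $\cE_\ba$ is the surface $Y_\ba$ with a general divisor $D$.

\subsection{The condition on the index}

\begin{pro}\label{pro:index}
Let $(X,D)\in\cP_{d,c}$, and let $x\in X$ be a singular point of index $n$. Then $n$ is $d$-admissible.
\end{pro}

\begin{proof}
Write $(x\in X)$ as $\frac1{n^2}(1,n\alpha-1)$. Let $f(z_1,z_2)$ be a semi-invariant equation of the preimage of $D$ on the smooth cover. Since $3D+dK_X\sim0$, the functions $f^3$ and $(z_1z_2)^d$ have the same character. So each monomial $z_1^iz_2^j$ of $f$ satisfies
\[
3\big(i+(n\alpha-1)j\big)\equiv dn\alpha\pmod{n^2}.
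\]
As $3\nmid n$, this gives $i-j=n\sigma$ with $\sigma\in\bZ$ and $3(\sigma+\alpha j)\equiv d\alpha\pmod n$.

Choose $0<\kappa<n$ with $\kappa\alpha\equiv1\pmod n$. Let $v$ be the monomial valuation with weights $(\kappa,n-\kappa)$. Then
\[
v(z_1^iz_2^j)=n(j+\kappa\sigma),\qquad 3(j+\kappa\sigma)\equiv d\pmod n .
\]
Hence $v(f)=nq$ for an integer $q\geq0$ with $3q\equiv d\pmod n$. On $X$ we have
\[
A_c(v)=n-cnq=cn\Big(\frac d3+s-q\Big)>0,\qquad\vol(v)=\frac1{n^2\kappa(n-\kappa)} .
\]
Theorem \ref{thm:volume} and \eqref{eq:scale} now give
\[
\frac d3+s-q\geq2s\sqrt{\kappa(n-\kappa)}\geq2s .
\]
Thus $d-3q$ is a positive multiple of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surfaces}}
Necessity is Proposition \ref{pro:index}. Conversely, suppose that all indices of $X$ are $d$-admissible. By Lemma \ref{lem:interpolation} and the openness of the klt condition, it is enough to find one $D$ with $(X,\frac3dD)$ klt. This is clear for $\bP^2$. Otherwise choose $\ba$ as in Lemma \ref{lem:largest}, so that $a_3$ is $d$-admissible. By Lemma \ref{lem:deform} and openness again, we may assume that $X=\bP_\ba$.

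A number $n$ prime to $3$ is $d$-admissible exactly when $rn\leq d$, where $r\in\{1,2,3\}$ is defined by $rn\equiv d\pmod3$. If $3\mid d$, then $r=3$ for every $n$. If $3\nmid d$, then $r\leq2$, and $2a_2\leq a_3\leq d$. In both cases $a_1$ and $a_2$ are $d$-admissible too. Write $d=3q_i+r_ia_i$ with $q_i\geq0$ and $r_i\geq1$, and consider the three monomials of degree $dN$
\[
x^{m^{(i)}}=(x_1x_2x_3)^{q_i}\,x_i^{r_iN/a_i},\qquad i=1,2,3 .
\]
Put $o=p(0)=(\frac d3,\frac d3,\frac d3)$, and let $V_i$ be the $i$-th vertex of $\Delta_d(\ba)$. Then $m^{(i)}-o=\frac{r_ia_i}d(V_i-o)$. So $o$ is an interior point of the convex hull of the $m^{(i)}$.

Let $D$ be a general member of the linear system spanned by these monomials. A nontrivial toric valuation is given by a vector $0\neq w\in\bR^3_{\geq0}$ with a zero entry, and
\[
A_{3/d}(w)=\frac3d\Big(\langle w,o\rangle-\min_i\langle w,m^{(i)}\rangle\Big)>0 .
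\]
On a toric log resolution of the linear system, the moving part of $D$ is smooth and transverse to the toric boundary by Bertini's theorem. Its coefficient is $\frac3d<1$. Hence $(X,\frac3dD)$ is klt.\qed

\section{Computation of the walls}\label{sec:walls}

\subsection{Critical pairs}

\begin{defn}
A pair $(X,D)\in\cP_{d,c}$ is \emph{critical at $c$} if $\Aut(X,D)$ has a one-parameter subgroup $\lambda$ such that the affine function $c'\mapsto\Fut_{c'}(\lambda)$ is not identically zero.
\end{defn}

The following lemma is a version of \cite[Proposition 3.18]{ADL}.

\begin{lem}\label{lem:critical}
A number $c$ is a wall if and only if some pair is critical at $c$. If a pair of $\cP_{d,c}$ does not lie in $\cP_{d,c-\epsilon}\cap\cP_{d,c+\epsilon}$, then its K-polystable degeneration is critical at $c$.
\end{lem}

\begin{proof}
For a critical pair, $\Fut_{c'}(\lambda)$ vanishes only at $c'=c$. So $\lambda$ or $\lambda^{-1}$ destabilizes the pair for every $c'\neq c$, and $c$ is a wall.

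Now let $(X,cD)$ be K-polystable and not critical, and let $T$ be a maximal torus of $\Aut(X,D)$. Then $\Fut_{c'}$ vanishes on $T$ for all $c'$, so $\beta_{c'}$ is invariant under twisting. Since $(X,cD)$ is klt, $v(D)/A_c(v)$ is bounded. Therefore $A_{c'}(v)/A_c(v)$ and $S_{c'}(v)/S_c(v)$ tend to $1$ as $c'\to c$, uniformly in $v$. By Theorem \ref{thm:torus}(2) and (3), the pair is K-semistable for all $c'$ near $c$. By openness, so is every pair that degenerates to it. This proves the remaining assertions.
\end{proof}

For a prime divisor $F$ on a Manetti surface, define $\delta_F>0$ by $F\sim_\bQ\delta_FH$. The criterion of \cite{IS} takes the following form.

\begin{lem}\label{lem:criterion}
Let $(X,D)$ be a Manetti pair, and let $\lambda$ be a nontrivial one-parameter subgroup of $\Aut(X,D)$. Then $(X,cD)$ is K-semistable if and only if $\Fut_c(\lambda)=0$ and every $\lambda$-invariant prime divisor $F\subset X$ satisfies
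\begin{equation}\label{eq:mult}
\mult_FD\leq\frac d3+s\Big(1-\frac1{\delta_F}\Big).
\end{equation}
\end{lem}

\begin{proof}
The Picard number is one, so \eqref{eq:scale} gives $S_c(F)=cs/\delta_F$. Thus \eqref{eq:mult} says that $\beta_c(F)\geq0$, and the conditions are necessary.

For the converse write $\bC(X)=K(u)$, where $K\cong\bC(\bP^1)$ is the field of invariants and $u$ is semi-invariant. Two invariant valuations with the same restriction to $K$ differ by a twist. Let $v$ be an invariant divisorial valuation. If $v|_K$ is trivial, then $\beta_c(v)=0$. Otherwise $v|_K$ is a positive multiple of $\ord_q$ for some $q\in\bP^1$. Choose $f\in K$ whose only zero is $q$, and a prime divisor $F\subset X$ along which $f$ vanishes. Then $F$ is invariant, and $v$ is a twist of a positive multiple of $\ord_F$. So $\beta_c(v)\geq0$ by Theorem \ref{thm:torus}(1), and Theorem \ref{thm:torus}(2) applies.
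\end{proof}

\subsection{Critical pairs on $\bP_\ba$}
Here $H=\cO(N)$, so $D$ is defined by a form of degree $dN$. Let $\Newt(D)\subset\Delta_d(\ba)$ be its Newton polygon. Write
\[
p(s)=o+s\tau,\qquad\tau=\big(1-N/a_i^2\big)_{i=1,2,3}.
\]
A toric valuation $w$ has log discrepancy $\sum w_i$ on $\bP_\ba$. The barycenter of $\Delta_1(\ba)$ is $(N/3a_i^2)_i$, so $S_c(w)=cs\sum w_iN/a_i^2$. By \eqref{eq:scale},
\begin{equation}\label{eq:toricbeta}
\beta_c(w)=c\Big(\langle w,p(s)\rangle-\min_{m\in\Newt(D)}\langle w,m\rangle\Big).
\end{equation}
Up to constants, the $\langle w,\cdot\rangle$ are all the affine functions on the plane of $\Delta_d(\ba)$.

\begin{pro}\label{pro:toric}
There are no critical pairs on $\bP^2$. For $\ba\neq(1,1,1)$, a pair $(\bP_\ba,D)$ is critical at $c$ if and only if, after an automorphism of $\bP_\ba$, the polygon $\Newt(D)$ is a segment $[m,m']$ as in \textup{(I)} and each non-toric component of $D$ satisfies \eqref{eq:mult}. Every segment as in \textup{(I)} arises in this way.
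\end{pro}

\begin{proof}
Let $(\bP_\ba,D)$ be critical. After conjugation $\lambda$ lies in the big torus, and $\wt_\lambda$ is a toric valuation $w$. Since $D$ is invariant, $\langle w,\cdot\rangle$ is constant on $\Newt(D)$, which is therefore a segment. It contains $p(s)$ by \eqref{eq:toricbeta}. If $s'$ corresponds to $c'$, then
\begin{equation}\label{eq:toricfut}
\Fut_{c'}(\lambda)=c'(s'-s)\langle w,\tau\rangle .
\end{equation}
Hence $\langle w,\tau\rangle\neq0$, and the segment meets $p(\bR)$ only once. This also excludes $\bP^2$, for which $\tau=0$. The inequalities \eqref{eq:mult} hold by Lemma \ref{lem:criterion}.

Conversely, let $\Newt(D)=[m,m']$ be as in (I). If $m=m'$, the pair is toric and \eqref{eq:toricbeta} vanishes identically. It is K-semistable by Theorem \ref{thm:torus}(2) and critical by \eqref{eq:toricfut}. If $m\neq m'$, write $m'-m=ku$ with $k\geq1$ and $u$ primitive. Let $u=u^+-u^-$ be the decomposition into positive and negative parts. Then $D$ has an equation
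\begin{equation}\label{eq:toriccurve}
x^{\min(m,m')}\prod_{\nu=1}^k\big(x^{u^+}-\mu_\nu x^{u^-}\big)=0,\qquad\mu_\nu\in\bC^*,
\end{equation}
where the minimum is taken entrywise. Choose $\lambda$ with $\langle w,u\rangle=0$. By \eqref{eq:toricfut}, $\Fut_{c'}(\lambda)$ vanishes exactly at $c'=c$. The invariant prime divisors are the coordinate curves and the curves $x^{u^+}=\mu x^{u^-}$. For the coordinate curves, \eqref{eq:mult} reads $\min(m_i,m_i')\leq p_i(s)$, which holds. The other curves have a common value $\delta$ of $\delta_F$. We claim that
\begin{equation}\label{eq:one}
\frac d3+s\Big(1-\frac1\delta\Big)\geq1 .
\end{equation}
The claim shows that \eqref{eq:mult} holds for those curves that are not components of $D$, and for all of them when the $\mu_\nu$ are distinct. By Lemma \ref{lem:criterion} it therefore completes the proof.

If $u_3\neq0$, then $\delta\geq a_3^2/N>1$ and \eqref{eq:one} is clear. If $u_3=0$, then $u=\pm(a_2^2,-a_1^2,0)$ and $\delta=a_1^2a_2^2/N$. The left side of \eqref{eq:one} is at least $p_2(s)$, and $p_2(s)\geq p_1(s)$. Suppose that $p_2(s)<1$. The integer $M=dN-a_3^2m_3$ then satisfies
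\[
a_1^2a_2^2\leq M=a_1^2p_1(s)+a_2^2p_2(s)<a_1^2+a_2^2 .
\]
This forces $a_1=1$ and $M=a_2^2$. But $M$ is divisible by $a_3>1$, which is prime to $a_2$. This contradiction proves \eqref{eq:one}.
\end{proof}

\subsection{Critical pairs on $X_\ba$}

\begin{pro}\label{pro:nontoric}
Let $\ba\neq(1,1,1)$ satisfy $a_0\geq2$. A pair $(X_\ba,D)$ is critical at $c$ if and only if, after an automorphism of $X_\ba$, the divisor $D$ has an equation
\begin{equation}\label{eq:nontoriccurve}
x_2^e\,y^iz^j\prod_{\nu=1}^k\big(y^{a_3}+\mu_\nu z^{a_0}\big)=0,\qquad\mu_\nu\in\bC^*,
\end{equation}
where $(e,i,j,k)$ satisfies \textup{(II)} and each component of $D$ satisfies \eqref{eq:mult}. Every solution of \textup{(II)} arises in this way.
\end{pro}

\begin{proof}
By adjunction $H=\cO(a_1a_2)$. The surface is not toric, so after conjugation we may assume that $\lambda$ acts on $(x_1,x_2,y,z)$ with weights $(1,-1,0,0)$. The Cox ring has a basis consisting of the monomials not divisible by $x_1x_2$.

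Let $v$ be the monomial valuation at $[1:0:0:0]$ with weights $(a_0,a_3)/a_1^2$ in the orbifold coordinates $(y,z)$. Its log discrepancy on $X_\ba$ is $3a_2/a_1$. On a section of $rH$ of $\lambda$-weight $\chi$ it takes the value $ra_2/a_1-\chi$, so $v=\wt_{-\lambda}$. The number of basis monomials of weight $\chi$ in $H^0(rH)$ is, up to a bounded error,
\[
\frac{ra_1a_2-a_1^2\chi}{a_0a_3}\quad\Big(0\leq\frac\chi r\leq\frac{a_2}{a_1}\Big),\qquad
\frac{ra_1a_2+a_2^2\chi}{a_0a_3}\quad\Big(-\frac{a_1}{a_2}\leq\frac\chi r\leq0\Big),
\]
and there are none outside these ranges. So $\chi/r$ has a triangular limit distribution, with mean $\frac13(\frac{a_2}{a_1}-\frac{a_1}{a_2})$. If the equation of $D$ has weight $\chi$, then \eqref{eq:scale} gives
\begin{align*}
\beta_c(v)&=\frac{3a_2}{a_1}-c\Big(\frac{da_2}{a_1}-\chi\Big)-3cs\Big(\frac{a_2}{a_1}-\frac{a_2^2-a_1^2}{3a_1a_2}\Big)\\
&=c\Big(\chi+s\,\frac{a_2^2-a_1^2}{a_1a_2}\Big).
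\end{align*}
Applying \eqref{eq:markov} to the triple with entries $a_0,a_1,a_2$ shows that $a_2\geq2a_1$. So this function of $c$ is not identically zero. It vanishes exactly when $\chi=-e<0$ and $s=a_1a_2e/(a_2^2-a_1^2)$.

A form of weight $-e$ is $x_2^e$ times a form in $y,z$, so it factors as in \eqref{eq:nontoriccurve}. Comparing degrees gives the second equation in (II). The two inequalities in (II) are \eqref{eq:mult} for the curves $y=0$ and $z=0$. This proves necessity.

Now assume (II). The other invariant prime divisors are $x_1=0$, $x_2=0$ and $y^{a_3}+\mu z^{a_0}=0$ with $\mu\neq0,1$. The last ones have $\delta_F>1$, so they satisfy \eqref{eq:mult} whenever $\mult_FD\leq1$. For $x_1=0$ with multiplicity $0$, and for $x_2=0$ with multiplicity $e$, the inequality \eqref{eq:mult} reads
\[
\frac{a_2e}{a_1+a_2}\leq\frac d3 .
\]
It holds because $a_2e\leq a_1d$ and $a_2\geq2a_1$. Thus \eqref{eq:mult} holds for all invariant curves that are not components of $D$. It holds for the components as well when the $\mu_\nu$ are distinct and different from $1$. We conclude by Lemma \ref{lem:criterion}.
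\end{proof}

\subsection{Proof of Theorem \ref{thm:walls}}
By Lemma \ref{lem:critical}, the walls are the values at which a critical pair exists. By Theorem \ref{thm:manetti}(3), the surface of such a pair is $\bP_\ba$ or a non-toric $X_\ba$. Propositions \ref{pro:toric} and \ref{pro:nontoric} give (I) and (II). Finally, $\bP_\ba$ has a point of index $a_3$ and $X_\ba$ has a point of index $a_2$, so the bounds follow from Proposition \ref{pro:index}.\qed

\section{Explicit walls in small and large degree}\label{sec:explicit}

\subsection{Degrees at most nine}
The $d$-admissible Markov numbers greater than $1$ are $2$ for $d=4,6,7,9$, and $2,5$ for $d=5,8$. In case (I) we have $p_3(s)>\frac d3$, so one endpoint of the segment has $m_3>\frac d3$.

For $\ba=(1,1,2)$ use the coordinates $k=(m_1-m_2)/2$ and $h=m_3$. The triangle is $\{h\geq0,\ |k|\leq d-2h\}$ and the line is $k=0$. A segment crossing the line at height $h>\frac d3$ gives the wall $c=3/(6h-d)$. The heights are $2$ for $d=4$, $3$ for $d=6$, and
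\begin{align*}
d=5:&\quad 2,\ \tfrac74;\\
d=7:&\quad 3,\ \tfrac{11}4,\ \tfrac83,\ \tfrac{21}8,\ \tfrac{13}5,\ \tfrac{18}7,\ \tfrac52,\ \tfrac{12}5;\\
d=8:&\quad 4,\ 3,\ \tfrac{14}5,\ \tfrac{11}4,\ \tfrac{19}7;\\
d=9:&\quad 4,\ \tfrac{15}4,\ \tfrac{11}3,\ \tfrac{29}8,\ \tfrac{18}5,\ \tfrac{25}7,\ \tfrac{32}9,\ \tfrac72,\ \tfrac{24}7,\ \tfrac{17}5,\ \tfrac{10}3,\ \tfrac{13}4,\ \tfrac{16}5 .
\end{align*}

For $\ba=(1,2,5)$ we have $p(s)=(\frac d3-9s,\frac d3-\frac32s,\frac d3+\frac35s)$. When $d=5$, the segments join $(0,0,2)$ to $(1,6,1)$, $(2,12,0)$ or $(6,11,0)$. They give $\frac{63}{115}$ and $\frac{54}{95}$. When $d=8$, they join $(1,1,3)$ to one of
\[
(2,7,2),\ (3,13,1),\ (7,12,1),\ (0,20,0),\ (4,19,0),\ (8,18,0),\ (12,17,0).
\]
They give $c=9q/(29q-75)$ with $q=17,18,19,21,23$.

Case (II) occurs only for $\ba=(1,5,13)$ and $e=1$, where $s=\frac5{24}$. The curve is $x_2=0$ for $d=5$ and $x_2yz=0$ for $d=8$, and the walls are $\frac8{15}$ and $\frac8{23}$. This completes Table \ref{tab:walls}.

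\subsection{Normalized triangles}
In the rest of this section $\ba\neq(1,1,1)$. Implied constants are independent of $\ba$ and $d$ unless we say otherwise. In the coordinates $t_i=a_i^2m_i/N$, the triangle $\Delta_d(\ba)$ becomes $\{t_i\geq0,\ \sum t_i=d\}$. We measure lengths and determinants in the plane coordinates $(t_1,t_2)$. Let
\[
\Gamma=\Big\{u\in\bZ^3\ \Big|\ \sum a_i^2u_i=0\Big\}.
\]
This lattice has a basis $(a_2^2,-a_1^2,0)$, $(u_1,u_2,1)$ with $-a_2^2<u_1\leq0$. In the new coordinates this basis has determinant $\pm1$, and by \eqref{eq:markov} its entries have absolute value less than $3$. So the lattices $\Gamma$ are unimodular and lie in a compact family. The usual counts of lattice points and of primitive vectors in large discs are therefore uniform in $\ba$.

Put $\pi_i=a_i^2/3N$, so that $\sum\pi_i=1$. Then $t_i(o)=d\pi_i$ and $t_i(\tau)=3\pi_i-1$. In particular $\|\tau\|\asymp1$, and $G=p(-\frac d3)$ is the barycenter of the triangle. We also have
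\begin{equation}\label{eq:integral}
N\tau\in\Gamma,\qquad m-o\in\tfrac\gamma3\Gamma\quad\text{for every integer point }m\in\Delta_d(\ba).
\end{equation}

\subsection{Proof of part (1) of Theorem \ref{thm:asymptotics}}

\subsubsection*{Upper bound}
Every triple that contributes has $a_3<3d^2$. There are $O(\log^2d)$ such triples by \cite{Zag}, and each gives at most $d$ walls of type (II). It remains to show that one triple gives $O(d^{10/3})$ walls of type (I). We count them in two ways.

First, one endpoint of the segment lies in the region $t_3>d\pi_3$. This is a triangle of side $d(1-\pi_3)\leq d/(3a_1^2)$. Since $a_1^2\leq a_3\leq d$, there are $O(d^2/a_1^4)$ choices for this endpoint, and so $O(d^4/a_1^4)$ segments.

Second, put $u=m'-m$. If $m=m'$, let $u$ instead be one of the above basis vectors that is not parallel to $\tau$. Then
\[
s=\frac{\det(m-o,u)}{\det(\tau,u)} .
\]
By \eqref{eq:integral}, the denominator is a nonzero element of $\frac1N\bZ$, and it has size $O(d)$. The condition $p_1(s)\geq0$ and \eqref{eq:markov} give $s\leq d/(3a_2^2)$. So the numerator is a nonzero element of $\frac13\bZ$ of size $O(d^2/a_2^2)$. This leaves $O(d^3N/a_2^2)=O(d^3a_1^2)$ values of $s$.

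The bound follows because $\min(d^4/a_1^4,\,d^3a_1^2)\leq d^{10/3}$.

\subsubsection*{Lower bound}
Let $d$ be large and put $L=d^{2/3}$. Choose consecutive odd-indexed Fibonacci numbers $a_1<a_2$ with $d^{1/6}\leq a_1\leq3d^{1/6}$. Then $a_2\leq3a_1$, and both $(1,a_1,a_2)$ and $\ba=(a_1,a_2,3a_1a_2-1)$ are Markov triples. For $\ba$ we have $N\asymp L$ and $d\pi_1\asymp d\pi_2\asymp L$.

The entries of $N\tau\in\bZ^3$ are $a_ja_k(a_i-a_ja_k)$, where $\{i,j,k\}=\{1,2,3\}$. Their greatest common divisor is prime to $N$. Modulo this divisor we get $a_1^2\equiv a_2^2\equiv1$ and $2a_1a_2\equiv1$, so it divides $3$. Hence a primitive vector $w\in\Gamma$ parallel to $\tau$ has length $\asymp L$.

In the plane coordinates $\tau=-(1,1)+o(1)$. Fix small discs $B$ around $(-\frac12,-\frac14)$ and $B'$ around $(\frac3{10},\frac1{10})$. Let $\mathcal M$ be the set of integer points in $o+d\pi_1B$, and let $\mathcal U$ be the set of primitive vectors of $\Gamma$ in $dB'$. Then $|\mathcal M|\asymp L^2$ and $|\mathcal U|\asymp d^2$.

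For $(m,u)\in\mathcal M\times\mathcal U$, the segment $[m,m+u]$ lies in $\Delta_d(\ba)$. It crosses $p(\bR)$ at a parameter $s(m,u)$ with $s(m,u)/(d\pi_1)$ close to $\frac18$, so it gives a wall. Moreover,
\begin{equation}\label{eq:sizes}
|\det(w,u)|\asymp Ld,\qquad|\det(w,m-o)|\asymp L^2 ,
\end{equation}
and each point of $\mathcal M$ has distance $\asymp L$ from each of these crossing points.

Let $Q$ be the number of quadruples with $s(m,u)=s(\tilde m,\tilde u)$. In such a quadruple $\tilde u$ is determined by $m,u,\tilde m$, because no two vectors of $\mathcal U$ are parallel. So those with $m=\tilde m$ contribute $O(L^2d^2)$. Fix $m\neq\tilde m$, and define an endomorphism of $\Gamma$ by
\[
\Phi(z)=3\det(w,z)\,(\tilde m-m)+3\det(w,m-o)\,z .
\]
Its determinant $9\det(w,m-o)\det(w,\tilde m-o)$ is a nonzero integer of size $O(L^4)$. The crossing point of $(m,u)$ is
\[
r=m-\frac{\det(w,m-o)}{\det(w,u)}\,u ,
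\]
so $\Phi(u)=3\det(w,u)(\tilde m-r)$. If $s(m,u)=s(\tilde m,\tilde u)$, it follows that $\Phi(u)=k\tilde u$ for an integer $k$, and $|k|\asymp L^2$ by \eqref{eq:sizes}. Applying the adjugate of $\Phi$ and using that $u$ is primitive, we get $k\mid\det\Phi$. By the divisor bound there are at most $d^{o(1)}$ possible values of $k$.

Let $g$ be the greatest common divisor of the matrix entries of $\Phi$. For fixed $k$, the vector $u$ lies in the sublattice $\{z\in\Gamma\mid\Phi(z)\in k\Gamma\}$. By the Smith normal form, its index is at least $|k|/g$. A sublattice of index $I$ contains $O(d^2/I+1)$ vectors of $\mathcal U$. Indeed, when these are ordered by slope, consecutive ones span non-overlapping triangles of area at least $I/2$. So the pair $(m,\tilde m)$ contributes at most $d^{o(1)}(gd^2/L^2+1)$ to $Q$.

Evaluating $\Phi$ at $w$ shows that $g\mid3\det(w,m-o)$. Evaluating it at a vector $z$ with $\det(w,z)=1$ then shows that $3(\tilde m-m)\in g\Gamma$. Hence the sum of $g$ over all pairs $m\neq\tilde m$ is
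\[
O\Big(L^2\sum_{g=O(L)}g\,(L/g)^2\Big)=O(L^4\log L).
\]
Since $L\leq d$, we obtain $Q\leq L^2d^{2+o(1)}$. By the Cauchy--Schwarz inequality, the number of distinct values $s(m,u)$ is at least
\[
\frac{|\mathcal M|^2|\mathcal U|^2}{Q}\geq L^2d^{2-o(1)}=d^{10/3-o(1)} .
\]
This proves part (1).\qed

\subsection{Proof of part (2) of Theorem \ref{thm:asymptotics}}
Note that $1-\frac d3c=s/(s+\frac d3)$. Consider a wall of type (I) with $m\neq m'$, and put $\ell(x)=\det(m'-m,x-m)$. The affine function $\ell\circ p$ vanishes exactly at $s$, so
\begin{equation}\label{eq:ratio}
1-\frac d3c=\frac{\ell(o)}{\ell(G)} .
\end{equation}
By \eqref{eq:integral}, $|\ell(o)|\geq\gamma/3$. The number $|\ell(G)|$ is twice the area of the triangle with vertices $G,m,m'$. It is convex in each of $m,m'$, so it is at most its value $d^2/3$ at two distinct vertices of $\Delta_d(\ba)$. This gives $1-\frac d3c\geq\gamma/d^2$.

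If $m=m'$, then $s>m_3-\frac d3\geq\gamma/3$. In case (II), $s>1/a_2\geq\gamma/d$, because $a_2$ is $d$-admissible. In both cases $s\geq\gamma/d$, which implies the same inequality.

For the asymptotic statement fix $\ba$ and the residue of $d$ modulo $3$. The integer points $m$ of the plane of $\Delta_d(\ba)$ are characterized by the class of $3(m-o)$ in $\Gamma/3\Gamma$. This class depends only on $d$ modulo $3$, and it is zero exactly when $3\mid d$. The primitive vectors in a nonzero class have dense directions. So we can fix a primitive $w\in\Gamma$, not parallel to $\tau$, such that $m=o+\frac\gamma3w$ is an integer point and the direction of $-w$ is as close as we like to that of $V_2-o$. From now on the implied constants may depend on $\ba$ and $w$.

Complete $w$ to a basis $w,z$ of $\Gamma$, and choose the sign of $z$ so that $z=\alpha w+\alpha'\tau$ with $\alpha'>0$. For large $d$ we have $m\in\Delta_d(\ba)$. Let $m'=m+z-kw$, where $k$ is the largest integer with $m'\in\Delta_d(\ba)$; then $k\asymp d$. The segment $[m,m']$ crosses $p(\bR)$ at the parameter $s=\gamma\alpha'/(3(k-\alpha))>0$. So it gives a wall, and $|\ell(o)|=\gamma/3$.

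The point $m$ has distance $O(1)$ from $o$, and $m'$ has distance $O(1)$ from the point where the ray $o-\bR_{\geq0}w$ leaves the triangle. Hence, as $d\to\infty$, the ratio $|\ell(G)|/d^2$ has a limit. By the choice of $w$ this limit is as close as we like to
\[
\frac{|\det(V_2-o,G-o)|}{d^2}=\frac{\pi_3-\pi_1}3 .
\]
Finally, $\pi_3-\pi_1\to1$ as $a_1\to\infty$. By \eqref{eq:ratio}, $\limsup d^2(1-\frac d3c_{\max})\leq\gamma$ in each residue class.\qed

\section{K-moduli and the minimal model program}\label{sec:MMP}

\begin{lem}\label{lem:divisor}
Suppose that $c$ is not a wall, and let $Z\subset\oP_{d,c}$ be a prime divisor. A general point of $Z$ is a pair that is K-stable for every coefficient in $[c,\frac3d)$. It is either a plane curve that is smooth or has a single node, or a general point of some $\cE_\ba$ with $a_3$ $d$-admissible.
\end{lem}

\begin{proof}
As $\oP_{d,c}$ is normal, $Z$ is Cartier at its generic point. So some prime divisor $\mathcal Z$ of the smooth stack $\cP_{d,c}$ dominates $Z$. Let $(X,D)$ be a general point of $\mathcal Z$. If $X=\bP^2$, then $D$ is smooth or has a single node, since the remaining curves have codimension at least two. Otherwise $\mathcal Z$ is open in some $\cE_\ba$, and $a_3$ is $d$-admissible by Proposition \ref{pro:index}.

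In both cases $(X,\frac3dD)$ is klt; in the second this is Theorem \ref{thm:surfaces}. Since $c$ is not a wall, the pair is K-semistable at $c-\epsilon$. Now apply Lemma \ref{lem:interpolation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MMP}]
(1) The pairs that are K-stable at both $c$ and $c'$ form a common open subset of $\oP_{d,c}$ and $\oP_{d,c'}$. If $c$ is not a wall, its complement in $\oP_{d,c}$ has codimension at least two by Lemma \ref{lem:divisor}. So the map is a birational contraction. If $c$ is a wall, the map is the composite of the birational contraction $\oP_{d,c'}\dashrightarrow\oP_{d,c-\epsilon}$ and the birational morphism $\oP_{d,c-\epsilon}\to\oP_{d,c}$.

(2) This follows from (1) as in \cite[Theorem 9.4]{ADL}; we include the argument. Normalize $\Lambda_c$ to be affine in $c$. It descends to the moduli space of a chamber for all $c$ in that chamber, and hence for all $c$. Let $b\geq c$ be a wall. Choose a common resolution $W$ with maps $f_\pm\colon W\to\oP_{d,b\pm\epsilon}$, and put $F=f_+^*\Lambda_c-f_-^*\Lambda_c$.

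The two bundles agree on the common K-stable locus, so by the proof of (1) we may regard $F$ as an $f_-$-exceptional $\bQ$-divisor. On $\oP_{d,b+\epsilon}$, the class $\Lambda_b$ is pulled back from $\oP_{d,b}$ and $\Lambda_{b+\epsilon}$ is ample. So $-\Lambda_c$ is nef over $\oP_{d,b}$, and $-F$ is $f_-$-nef. The negativity lemma gives $F\geq0$. Thus the section rings of $\Lambda_c$ on the two sides of $b$ agree.

After crossing all walls $b\geq c$ we reach $\oP_{d,c-\epsilon}$. There $\Lambda_c$ is the pullback of an ample class under the birational morphism to the normal variety $\oP_{d,c}$. This proves (2).

(3) By Theorem \ref{thm:surfaces}, $\cE_\ba$ meets some $\cP_{d,c}$ exactly when $a_3$ is $d$-admissible. In that case Theorem \ref{thm:Kmoduli}(1) and (2) show that there is a smallest such coefficient $c_\ba$, and that it is a wall. A pair in $\cE_\ba\cap\cP_{d,c_\ba}$ is unstable at $c_\ba-\epsilon$. Its K-polystable degeneration is critical by Lemma \ref{lem:critical}, and it lies in the closed substack $\cE_\ba$. No pair of $\cE_\ba$ is critical at a smaller coefficient. So $c_\ba$ is the wall described in the statement.

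For $c>c_\ba$, a general pair of $\cE_\ba$ is K-stable by Theorem \ref{thm:surfaces} and Lemma \ref{lem:interpolation}. Hence $\cE_\ba$ defines a prime divisor $E_\ba\subset\oP_{d,c}$. These divisors are distinct by Lemma \ref{lem:largest}.

Let $c$ not be a wall, and let $U\subset\oP_{d,c}$ be the moduli space of smooth plane curves. By Lemma \ref{lem:divisor}, the prime divisors outside $U$ are the discriminant and the $E_\ba$ with $c_\ba<c$. Every prime divisor of $U$ is the zero set of an $\mathrm{SL}_3$-invariant form. A power of this form, divided by a power of the discriminant, is a function on $U$, so $\Cl(U)_\bQ=0$. The discriminant is irreducible, so every unit on $U$ is constant. Therefore the prime divisors outside $U$ form a basis of $\Cl(\oP_{d,c})_\bQ$.
\end{proof}

\section{Further discussion}\label{sec:further}

\subsection{Growth of the class group}
A Markov number is $d$-admissible if it is at most $\frac d3$, and it is not if it exceeds $d$. By \cite{Zag}, the number of Markov triples with $a_3\leq x$ is asymptotic to $C\log^2x$, where $C\approx0.1807$. Theorem \ref{thm:MMP}(3) therefore gives
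\[
\operatorname{rank}\Cl\big(\oP_{d,\frac3d-\epsilon}\big)\sim C\log^2d .
\]
In particular, all but $O(\log^2d)$ of the $d^{10/3+o(1)}$ wall crossings are isomorphisms in codimension one.

\subsection{Changing the degree}
If $c$ is a wall in degree $d$, then $c/(1+c)$ is a wall in degree $d+3$, with the same value of $s$. Indeed, one adds $(1,1,1)$ to $m$ and $m'$ in case (I), and adds $1$ to $i$ and $j$ in case (II). Geometrically this adds an anticanonical cycle to the curve. In Table \ref{tab:walls}, the five walls for quintics reappear in this way among the eleven walls for octics.

The error term in Theorem \ref{thm:asymptotics}(1) comes from the sum over Markov triples and from the divisor bound. We do not know whether it can be removed.

\begin{question}
Is the number of walls in degree $d$ bounded above and below by positive constant multiples of $d^{10/3}$?
\end{question}

\end{document}
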